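\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathbf{e}}

\title{Singularity of sparse random regular graphs:\\ sharp bounds in degrees three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Consider the adjacency matrix of a uniformly random (undirected) $d$-regular graph on $n$ vertices, for fixed $d\ge3$. Huang showed that its singularity probability is polynomially small in $n$, and Vu asked for the correct exponent. We answer this question for $d=3$ and $d=4$: the probability is $(8/9+o(1))/n$ in the first case and $n^{-2+o(1)}$ in the second. For $d\ge5$ we prove the upper bound $n^{-d/2+o(1)}$, whose exponent is within a factor of two of the truth. The previous exponent was at most $1/8$ for every $d$.
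\end{abstract}

\section{Introduction}

Fix $d\ge3$, and let $A_{n,d}$ be the adjacency matrix of a uniformly random simple $d$-regular graph on $n$ labelled vertices (we always assume that $dn$ is even). Vu conjectured that $A_{n,d}$ is nonsingular with probability $1-o(1)$. This was proved by Huang~\cite{Hua21} and, for even $n$, by M\'esz\'aros~\cite{Mes20} and Nguyen and Wood~\cite{NW18}. Huang's proof is quantitative: it bounds the singularity probability by $n^{-1/9+o(1)}$ for $d=3$, and by $n^{-1/8+o(1)}$ for $d\ge4$.

In the other direction, call two vertices \emph{twins} if they have the same neighbourhood. Twins give two equal rows, and Huang observed that they occur with probability of order $n^{-(d-2)}$. In his survey, Vu~\cite[Section~5]{Vu21} posed the problem of finding the sharp exponent. We solve this problem for cubic graphs, where we also find the leading constant.

\begin{thm}\label{thm:cubic}
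We have
\[
\Pr(A_{n,3}\text{ is singular})=\left(\frac89+o(1)\right)\frac1n.
\]
Moreover, the probability that a random cubic graph is singular but has no twins is $O(n^{-11/10})$.
\end{thm}

For larger degrees we obtain an exponent that grows linearly with $d$. It solves the problem for $d=4$.

\begin{thm}\label{thm:general}
For every fixed $d\ge4$ we have
\[
\Omega\bigl(n^{-(d-2)}\bigr)\le\Pr(A_{n,d}\text{ is singular})\le n^{-d/2+o(1)}.
\]
In particular, $\Pr(A_{n,4}\text{ is singular})=n^{-2+o(1)}$.
\end{thm}

For matrices with independent entries, there are by now several theorems saying that singularity is mostly caused by the simplest dependencies (see for example \cite{HSW26,JSS21,LT22}). As far as we know, Huang's exponents were the best available for undirected regular graphs of fixed degree. Nguyen and Pan~\cite{NP23} proved the bound $n^{-1/3+o(1)}$ for the directed model. Other recent work concerns the singularity of dense regular graphs~\cite{SWYY26} and bulk universality in fixed degree~\cite{HHW26,OAI26}.

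Our proof shares some ingredients with the approach of Ferber, Kwan and Sauermann~\cite{FKS22} to sparse matrices with independent rows. They reduce an integer kernel vector modulo a convenient integer and look at its largest \emph{fibre} (a fibre is the set of all indices at which a given value is taken). Vectors with a very large fibre are ruled out by a union bound. For the others, they get anticoncentration by making independent random choices inside disjoint pairs.

We make a similar division, and use the symmetry of the matrix to get more out of the reduction. If $v$ is an integer vector with $Av=0$, then $v^TAv\equiv0\pmod{p^2}$, and this congruence can be checked knowing only $v$ modulo $p$. So, a count of vectors over $\ZZ_p$ can give a probability bound of order $p^{-2}$, where Huang's count gives $p^{-1}$. This is the $p$-adic form of the familiar fact that Rayleigh quotients are accurate to second order. Similar congruences are used in work on spectral characterisations of graphs~\cite{Wan17}.

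The paper is organised as follows. In Section~\ref{sec:general} we turn the above observation into a general lemma, which holds for every random multigraph. In Section~\ref{sec:regular} we use it to prove both theorems, assuming a moment estimate for certain exponential sums (Lemma~\ref{lem:moment}). That estimate is the main technical ingredient, and is proved in Section~\ref{sec:moment}. It replaces the local limit theorems of \cite{Hua21,NP23}, and it allows $p$ to be nearly as large as $n^{d/4}$.

We stress that for $d\ge5$ we do not determine the exponent, which we expect to be $d-2$. Our proof bounds about $p^{2n}$ exponential sums in absolute value, and needs the total to be smaller than $p^n$. One expects a typical sum to have size about $n^{-dn/4}$, so a better exponent than $d/2$ seems to require cancellation between different sums.

\medskip
\noindent\textit{Notation.} Logarithms are natural, $\e(\theta)=\exp(2\pi i\theta)$, and $[s]=\{1,\dots,s\}$. Asymptotic notation refers to $n\to\infty$. Implied constants may depend on $d$ and on any parameter described as fixed. ``Singular'' means singular over $\mathbb{Q}$, and $\ker_pA$ is the kernel of $A$ over $\ZZ_p$. In the adjacency matrix of a multigraph, a loop contributes $2$ to the diagonal. Sums and products over edges are taken with multiplicity.

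\section{A general lemma}\label{sec:general}

Let $p$ be an odd prime. For each $t\in\{0,\dots,p-1\}$ we define an abelian group $R_t$ of order $p^2$ and a function $\chi_t:R_t\times R_t\to\CC$, by
\begin{align*}
R_0&=\ZZ_p\times\ZZ_p, & \chi_0\bigl((x,y),(x',y')\bigr)&=\e\bigl((xy'+x'y)/p\bigr),\\
R_t&=\ZZ_{p^2}, & \chi_t(a,b)&=\e(tab/p^2)\qquad(t\ne0).
\end{align*}
Each $\chi_t$ is symmetric, and $b\mapsto\chi_t(\cdot,b)$ is an isomorphism from $R_t$ to its group of characters. Given a random multigraph $G$ on $[n]$, put
\[
\Phi_t(z)=\E\prod_{uv\in E(G)}\chi_t(z_u,z_v)\qquad\text{for }z\in R_t^n.
\]
Given also a set $\cN\subseteq\ZZ_p^n$, let $\cZ_0\subseteq R_0^n$ be the set of pairs $(x,y)\in\ZZ_p^n\times\ZZ_p^n$ with $x\notin\cN$ and $y\notin\cN$. For $t\ne0$, let $\cZ_t$ be the set of $z\in R_t^n$ whose reduction modulo $p$ is not in $\cN$.

\begin{lem}\label{lem:general}
Let $A$ be the adjacency matrix of any random multigraph $G$ on $[n]$. Let $\cN\subseteq\ZZ_p^n$ be closed under scalar multiplication. Then the probability that $A$ is singular and $\cN\cap\ker_pA$ contains no nonzero vector is at most
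\begin{align}
&\frac2{p^2}\left(\E|\cN\cap\ker_pA|+\frac{|\cN|^2}{p^n}\right)\label{eq:major}\\
&\qquad+\max_t\ p^{-n}\sum_{z\in\cZ_t}|\Phi_t(z)|.\label{eq:minor}
\end{align}
\end{lem}

\begin{proof}
For $z\in\ZZ^n$ let $f(z)=\sum_{uv\in E(G)}z_uz_v=z^TAz/2$, and note that
\begin{equation}\label{eq:lift}
f(x+py)\equiv f(x)+p\,y^TAx\pmod{p^2}.
\end{equation}
So, for $x\in\ker_pA$, the value of $f$ modulo $p^2$ is the same for all integer lifts of $x$. This value is a multiple of $p$. Let $X$ be the number of $x\in\ker_pA\setminus\cN$ for which it is zero.

If $A$ is singular then it has an integer kernel vector $v$ whose entries have no common factor. The vectors $v,2v,\dots,(p-1)v$ are distinct and nonzero modulo $p$, and $f$ vanishes on all of them. Hence $X\ge p-1$ on the event in the lemma, and its probability is at most $\E X/(p-1)$.

Representing elements of $\ZZ_p$ by $0,\dots,p-1$, orthogonality of characters gives
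\[
\E X=\frac1p\sum_{t=0}^{p-1}S_t,\qquad\text{where}\quad S_t=p^{-n}\sum_{x\notin\cN}\ \sum_{y\in\ZZ_p^n}\E\,\e\left(\frac{tf(x)}{p^2}+\frac{y^TAx}p\right).
\]
For $t\ne0$, replace $y$ by $ty$ and use \eqref{eq:lift} with $z=x+py$. This shows that $S_t=p^{-n}\sum_{z\in\cZ_t}\Phi_t(z)$. In $S_0$, the terms with $y\notin\cN$ contribute $p^{-n}\sum_{z\in\cZ_0}\Phi_0(z)$. The terms with $y\in\cN$ would contribute exactly $\E|\cN\cap\ker_pA|$ if $x$ ranged over all of $\ZZ_p^n$, and leaving out $x\in\cN$ changes this by at most $|\cN|^2/p^n$. The lemma follows from the triangle inequality.
\end{proof}

\section{Singularity of random regular graphs}\label{sec:regular}

From now on $G$ is sampled from the \emph{configuration model}: each vertex has $d$ half-edges, and the $dn$ half-edges are paired uniformly at random. Conditioned on being simple, $G$ is a uniformly random $d$-regular graph. We use the following standard fact~\cite{BC78,Bol80}. For bounded degrees $d_1,\dots,d_n$ with sum $2m\to\infty$, a random pairing is simple with probability $e^{-\lambda-\lambda^2}+o(1)$, where $\lambda=\sum_id_i(d_i-1)/(4m)$. Equivalently, the number of simple graphs with these degrees is
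\begin{equation}\label{eq:BC}
\bigl(e^{-\lambda-\lambda^2}+o(1)\bigr)\frac{(2m-1)!!}{\prod_id_i!}.
\end{equation}
In particular, conditioning $G$ to be simple increases probabilities by at most a constant factor.

Let $r=\lfloor n/\log^2n\rfloor$, and take
\[
\cN=\{x\in\ZZ_p^n:x\text{ has a fibre of size at least }n-r\}.
\]
If $d=3$, let $\alpha=11/20$. If $d\ge4$, let $\alpha=d/4-\eps$ for a fixed $0<\eps<1/2$. In both cases $\alpha<d/4$. Call a vertex set $S$ \emph{closed} if no vertex outside $S$ is joined to $S$ by exactly one edge. The support of any vector in $\ker_pA$ is closed.

We need three lemmas. The first two will bound \eqref{eq:minor}, and the third will bound \eqref{eq:major}.

\begin{lem}\label{lem:moment}
Fix real numbers $q>2/d$ and $\delta>0$. If $p$ is an odd prime with $p^2\le n^{qd/2-\delta}$, then for every $t$ we have
\[
\sum_{z\in R_t^n}|\Phi_t(z)|^q\le p^n\exp\bigl(n^{1-\Omega(1)}\bigr).
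\]
\end{lem}

\begin{lem}\label{lem:inverse}
Let $p\le n^\alpha$ be an odd prime. For every $t$, all but at most $(0.9+o(1))^np^n$ of the vectors $z\in\cZ_t$ satisfy $|\Phi_t(z)|\le\exp(-\Omega(n/\log^{10}n))$.
\end{lem}

\begin{lem}\label{lem:sparse}
The expected number of closed sets $S$ with $3\le|S|\le r$ is $O(n^{-3(d-2)/2})$. Also, for any prime $p$ with $d<p\le n^\alpha$ we have $\E|\cN\cap\ker_pA|=1+o(1)$.
\end{lem}

\begin{proof}[Proof of Theorems~\ref{thm:cubic} and~\ref{thm:general}]
Choose a prime $p$ with $n^\alpha/4\le p\le n^\alpha$. Since $\alpha<d/4$, Lemma~\ref{lem:moment} applies with some fixed $q<1$. Write $|\Phi_t|=|\Phi_t|^{1-q}|\Phi_t|^q$ for the vectors satisfying the bound in Lemma~\ref{lem:inverse}, and use $|\Phi_t|\le1$ for the others. We find that \eqref{eq:minor} is at most
\[
(0.9+o(1))^n+\exp\bigl(n^{1-\Omega(1)}-\Omega(n/\log^{10}n)\bigr)=o(p^{-2}).
\]
Next, $|\cN|\le\binom nrp^{r+1}=e^{o(n)}$, so Lemma~\ref{lem:sparse} shows that \eqref{eq:major} is $O(p^{-2})$.

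It remains to consider nonzero $x\in\cN\cap\ker_pA$. As $dr<n$, some vertex has all its neighbours in the largest fibre of $x$. Since $p>d$, the value of $x$ on that fibre must be zero. So the support of $x$ is a closed set of size at most $r$. If $G$ is simple then this support cannot be a single vertex, and if it has two vertices then they are twins. By Lemmas~\ref{lem:general} and~\ref{lem:sparse}, a uniformly random $d$-regular graph is therefore singular without having twins with probability
\begin{equation}\label{eq:notwins}
O\bigl(p^{-2}+n^{-3(d-2)/2}\bigr)=O(n^{-2\alpha}).
\end{equation}

Let $Y$ be the number of pairs of twins in a uniformly random $d$-regular graph. If we specify two twins and their neighbourhood, the rest of the graph is an arbitrary simple graph on $n-2$ vertices in which $d$ specified vertices have degree $d-2$ and the others have degree $d$. By \eqref{eq:BC},
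\[
\E Y=(1+o(1))\binom n2\binom{n-2}d\frac{(d!)^2(d(d-1))^d}{(dn)^{2d}}=(1+o(1))\frac{d!}2\left(1-\frac1d\right)^dn^{-(d-2)}.
\]
The union of two different pairs of twins is a closed set of size $3$ or $4$, so $\E[Y(Y-1)]=o(\E Y)$ by Lemma~\ref{lem:sparse}. Hence $\Pr(Y\ge1)=(1+o(1))\E Y$. For $d=3$ this is $(8/9+o(1))/n$, and \eqref{eq:notwins} gives Theorem~\ref{thm:cubic}. For $d\ge4$ we have $d-2\ge d/2$, and Theorem~\ref{thm:general} follows because $\eps$ can be arbitrarily small.
\end{proof}

Even very sparse vectors have many possible values when $p$ is large. To count them, we compare $G$ with a smaller configuration model and apply Lemma~\ref{lem:moment} there.

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Let $1\le s\le r$ and $w=2ds$. Write $\Pr_k$ for probability in the configuration model on $k$ vertices. Consider any property $\cE$ that depends only on the pairs containing a half-edge of $[s]$, is unaffected by relabelling the other vertices, and implies that $[s]$ is closed. We claim that
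\begin{equation}\label{eq:compare}
\Pr\nolimits_n(\cE)\le e^w(w/n)^{ds/2}\Pr\nolimits_w(\cE).
\end{equation}
Indeed, classify the outcomes by the number $j$ of edges inside $[s]$ and the number $m$ of neighbours of $[s]$ outside $[s]$. There are $ds-j$ edges meeting $[s]$, and closedness implies $m\le ds/2-j$. For $k\in\{w,n\}$, such outcomes contribute
\[
c_{j,m}\binom{k-s}m\prod_{i=1}^{ds-j}\frac1{dk-2i+1}
\]
to $\Pr_k(\cE)$, where $c_{j,m}$ does not depend on $k$. Passing from $k=w$ to $k=n$ multiplies this by at most $(n^m/m!)(w/n)^{ds-j}\le e^w(w/n)^{ds-j-m}$. This proves \eqref{eq:compare}.

Since $\binom ns\le(en/s)^s$, there is a constant $C$ such that the expected number of closed sets of size $s$ is at most $(C(s/n)^{d/2-1})^s$. Summing over $3\le s\le r$ gives the first assertion.

Now let $K_s$ be the expected number of vectors in $\ker_pA$ with support contained in $[s]$, in the model on $w$ vertices. Apply \eqref{eq:compare} to the property $Ax=0$, for each $x$ with support exactly $[s]$. As we saw above, every vector in $\cN\cap\ker_pA$ has support of size at most $r$, so
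\[
\E|\cN\cap\ker_pA|\le1+\sum_{s=1}^r\bigl(C(s/n)^{d/2-1}\bigr)^sK_s.
\]
It therefore suffices to show that, uniformly in $s\le r$,
\begin{equation}\label{eq:goal}
(s/n)^{d/2-1}K_s^{1/s}=o(1).
\end{equation}
We will use two estimates. For any fixed $\delta>0$,
\begin{equation}\label{eq:K}
K_s^{1/s}\le p^{1-1/d}\qquad\text{and}\qquad K_s^{1/s}=O\bigl(1+n^\delta ps^{-d/4}\bigr).
\end{equation}
For the first, every column of $A$ is nonzero modulo $p$, and every row has at most $d$ nonzero entries. So in the submatrix formed by any $s$ columns, at least $s/d$ rows are needed to span the row space.

The second estimate follows from $K_s\le p^s$ if $s^{d/4}\le n^\delta$, so suppose otherwise. Fix an integer $J\ge2\alpha/\delta$, and let $\theta$ be the largest element of $\{1/J,2/J,\dots,1\}$ with $p^\theta\le n^{-\delta/2}s^{d/4}$. This exists because $p^{1/J}\le n^{\delta/2}$, and it satisfies $p^{1-\theta}\le\max(1,n^\delta ps^{-d/4})$. With $q=1/\theta$ we have $p^2\le w^{qd/2-\delta}$. There are only $J$ possible values of $q$, and $w\to\infty$, so we may apply Lemma~\ref{lem:moment} to the model on $w$ vertices. In that model $K_s=p^{-w}\sum\Phi_0(x,y)$, where the sum is over the $p^{s+w}$ pairs $(x,y)$ with $x$ supported inside $[s]$. By H\"older's inequality,
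\[
K_s\le p^{-w}(p^we^w)^\theta(p^{s+w})^{1-\theta}\le e^wp^{(1-\theta)s},
\]
which proves \eqref{eq:K}.

If $d\ge4$, take $\delta=\eps/2$. Then $(s/n)^{d/2-1}n^\delta ps^{-d/4}\le(s/n)^{d/4-1}n^{-\eps/2}=o(1)$, giving \eqref{eq:goal}. If $d=3$ and $s\le n^{1/4}$, the first estimate bounds the left side of \eqref{eq:goal} by $n^{-3/8+11/30}=o(1)$. If $d=3$ and $s>n^{1/4}$, the second estimate with $\delta=1/100$ bounds it by $o(1)+O(n^{1/20+1/100-1/16})=o(1)$.
\end{proof}

For Lemma~\ref{lem:inverse} we use random pairs, as does \cite[Section~4]{FKS22}: here we pair up edges, and randomly decide whether to switch each pair. If this gives little cancellation, then most entries of $z$ must lie in a small structured set.

\begin{proof}[Proof of Lemma~\ref{lem:inverse}]
We drop the subscript $t$. Let $\tau=1/100$ and $\rho=\log^{-5}n$, and call $(a,b)\in R^2$ \emph{active} if $|\chi(a,b)-1|>\tau$. Given $z\in\cZ$, let $\mu$ be the law of $z_u-z_v$ for independent uniformly random $u,v\in[n]$.

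First suppose that a pair with law $\mu\times\mu$ is active with probability at least $\rho$. Generate $G$ by listing the half-edges in random order and cutting the list into quadruples (if two half-edges are left over, pair them). For a quadruple of half-edges at vertices $u,v,u',v'$, toss a fair coin to choose between the edges $uv,u'v'$ and the edges $uv',u'v$. Averaging over the coins first gives
\[
|\Phi(z)|\le\E\prod_{(u,v,u',v')}\frac{|1+\chi(z_u-z_{u'},z_v-z_{v'})|}2.
\]
Every factor is at most $1$, and a factor coming from an active pair is at most $1-\tau^2/8$. For each of the first $\lfloor\rho n/100\rfloor$ quadruples, the conditional law of $(u,v,u',v')$ given the earlier ones is within total variation distance $\rho/2$ of uniform on $[n]^4$. Hence
\[
|\Phi(z)|\le(1-\rho\tau^2/16)^{\lfloor\rho n/100\rfloor}=\exp(-\Omega(n/\log^{10}n)).
\]

It remains to count the $z\in\cZ$ for which this probability is less than $\rho$. For $a\in R$ let $g(a)=\mu\{b:(a,b)\text{ is active}\}$, and put $m=\lceil\log^7n\rceil$. By sampling from $\mu$ and applying Hoeffding's inequality, we can find $b_1,\dots,b_m\in R$ such that for every $a$, the proportion of active pairs among the $(a,b_i)$ is within $\sqrt\rho$ of $g(a)$. Let $B$ be the set of $a$ for which this proportion is at most $2\sqrt\rho$, and let
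\[
D=\{b\in R:(a,b)\text{ is active for at most }\tau|B|\text{ elements }a\in B\}.
\]
Both sets contain $0$, and both are determined by $b_1,\dots,b_m$. Since $\{g\le\sqrt\rho\}\subseteq B\subseteq\{g\le3\sqrt\rho\}$, Markov's inequality gives $\mu(B)\ge1-\sqrt\rho$ and $\mu(D)\ge1-3\sqrt\rho/\tau$. As $\sqrt\rho\,n=o(r)$, there is $c\in R$ such that all but at most $r$ entries of $z$ lie in $c+(B\cap D)$.

We claim that $|B\cap D|\le0.9p$. This will finish the proof, since the number of possibilities for $z$ is then at most
\[
p^{2(m+1)}\binom nrp^{2r}(0.9p)^n=(0.9+o(1))^np^n.
\]

Suppose that $|B\cap D|>0.9p$, and let $H=D-D$. The average of $|\chi(a,b)-1|$ over $a\in B$ is at most $3\tau$ if $b\in D$, so it is at most $6\tau$ if $b\in H$. By Parseval's identity,
\[
(1-6\tau)^2|H|\le\sum_{b\in R}\Bigl|\frac1{|B|}\sum_{a\in B}\chi(a,b)\Bigr|^2=\frac{p^2}{|B|}.
\]
Thus $|H|\le1.3p<\frac32|D|$, and a classical argument of Freiman shows that $H$ is a subgroup. Indeed, for $b,b'\in D$ the sets $D-b$ and $D-b'$ lie in $H$, so they share more than $|D|/2$ elements. That is, $|D\cap(D+h)|>|D|/2$ for each $h\in H$. So for $h,h'\in H$ the sets $D+h$ and $D+h'$ intersect, which means that $h-h'\in H$. Since $0.9p<|H|\le1.3p$, this subgroup has order $p$.

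Let $H^\perp=\{a:\chi(a,b)=1\text{ for all }b\in H\}$, which also has order $p$. Averaging $\chi$ over $B\times H$ gives $|B\cap H^\perp|\ge0.94|B|$, so $|B\setminus H^\perp|\le0.07p$. But $|B\cap H|>0.9p$, so $|H\cap H^\perp|>0.8p>1$, and therefore $H=H^\perp$. If $t\ne0$ then $H=p\ZZ_{p^2}$. If $t=0$ then each $(x,y)\in H$ satisfies $2xy=0$, so $H$ is one of the two coordinate axes. In either case, having all but $r$ entries of $z$ in $c+H$ contradicts $z\in\cZ$.
\end{proof}

\section{The moment estimate}\label{sec:moment}

In this section we prove Lemma~\ref{lem:moment}. Again we drop the subscript $t$. Let $Q=|R|=p^2$ and $\sigma=qd>2$, so that $Q\le n^{\sigma/2-\delta}$. Put $L=n^\gamma$ and $W=(QL)^{1/\sigma}$, where $\gamma>0$ is a constant small enough that
\begin{equation}\label{eq:room}
L^{2\sigma+8}W^2\le n.
\end{equation}

The plan is to attach weights to the entries of $z$, in such a way that the weighted matrix $(\chi(z_u,z_v))_{u,v}$ still has norm at most about $n$. Large weights will force $\Phi(z)$ to be small, while few vectors $z$ will have small weights. The first ingredient converts a norm bound into a bound on an average over pairings.

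\begin{lem}\label{lem:pairing}
Let $M$ be a complex symmetric $n\times n$ matrix with operator norm at most $\kappa n$, where $\kappa\ge1$. Suppose that its entries have absolute value at most $\sqrt n/L$. Then
\[
\Bigl|\E\prod_{uv\in E(G)}M_{uv}\Bigr|\le(dn+1)\,\kappa^{dn/2}\exp\bigl(O(n/\sqrt L)\bigr).
\]
\end{lem}

\begin{proof}
Let $s_1,\dots,s_n\le\kappa$ be the singular values of $M/n$. We have $\sum_is_i^2\le n/L^2$, so $\sum_is_i\le n/L$. By the Takagi factorisation~\cite[Corollary~4.4.4]{HJ13}, $M=nU\operatorname{diag}(s_i)U^T$ for some unitary $U$. Let $g$ be a standard real Gaussian vector, and put $\xi=\sqrt n\,U\operatorname{diag}(\sqrt{s_i})g$, so that $\E[\xi_u\xi_v]=M_{uv}$. Write $m=dn/2$. Wick's formula and the inequality of arithmetic and geometric means give
\[
(2m-1)!!\,\Bigl|\E\prod_{uv\in E(G)}M_{uv}\Bigr|=\Bigl|\E\prod_{u=1}^n\xi_u^d\Bigr|\le\E\Bigl(\frac1n\sum_u|\xi_u|^2\Bigr)^m=\E\Bigl(\sum_is_ig_i^2\Bigr)^m.
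\]
Let $\beta=(1-L^{-1/2})/\kappa$. Since $y^m\le m!(2/\beta)^me^{\beta y/2}$ for $y\ge0$, the right side is at most
\[
m!(2/\beta)^m\prod_i(1-\beta s_i)^{-1/2}\le m!(2/\beta)^m\exp\Bigl(\sqrt L\sum_is_i\Bigr).
\]
The result follows from $(2m-1)!!\ge2^mm!/(2m+1)$.
\end{proof}

Next we construct the weights. For $F:R\to\CC$ write $\|F\|_\sigma=(\sum_{a\in R}|F(a)|^\sigma)^{1/\sigma}$. Let $\cF$ be the set of functions
\[
F=\sum_{b\in R}c_b\chi(\cdot,b)\qquad\text{with}\qquad\sum_b|c_b|\le L\quad\text{and}\quad\|F\|_\sigma\le1.
\]

\begin{lem}\label{lem:weights}
There is a family $\mathcal V$ of $\exp(n^{1-\Omega(1)})$ functions $\nu:R\to[1/(QL),2]$, each satisfying $\sum_a\nu(a)\le1+1/L$, with the following property. For every $z\in R^n$ there is $\nu\in\mathcal V$ such that
\[
\frac1n\sum_{u=1}^n|F(z_u)|^2\,\nu(z_u)^{-2/\sigma}\le1+n^{-\Omega(1)}\qquad\text{for all }F\in\cF.
\]
\end{lem}

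This is in the spirit of restriction estimates for random sets of characters~\cite{Bou89,RV08}, but $z$ is arbitrary. As in \cite{RV08}, we discretise $\cF$ by Maurey's sampling method. We then choose $\nu$ by penalised maximum likelihood, as in minimum complexity density estimation~\cite{BC91}.

\begin{proof}
Let $\Theta=\{2^{-i}:1\le i\le\log^2n\}$. We first show that for each $\theta\in\Theta$ there is a set $\cF_\theta\subseteq\cF$ with
\[
\log|\cF_\theta|=O(L^2\theta^{-2}\log^2n)
\]
such that each member of $\cF$ is uniformly within $\theta$ of a member of $\cF_\theta$. Every $F\in\cF$ is the expectation of a random function of the form $2L\zeta\chi(\cdot,b)$, with $b\in R$ and $\zeta\in\{0,\pm1,\pm i\}$. By Hoeffding's inequality, for some $m=O(L^2\theta^{-2}\log n)$, there is an average of $m$ such functions that is uniformly within $\theta/2$ of $F$. There are at most $(5Q)^m$ averages. For each one that is within $\theta/2$ of a member of $\cF$, put one such member in $\cF_\theta$.

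A \emph{step} is a triple $(\theta,\tau,F')$ with $\theta,\tau\in\Theta$ and $F'\in\cF_\theta$. It has \emph{cost} $\theta^{-2}$, and it acts on functions by $\nu_0\mapsto(1-\tau)\nu_0+\tau|F'|^\sigma$. Starting from the zero function, any finite sequence of steps produces a nonnegative function $\nu_0$ with sum at most $1$. We associate to the sequence the function $\nu=\nu_0+1/(QL)$, and its cost is the sum of the costs of its steps.

The sum of $\exp(-L^3\theta^{-2})$ over all steps is at most $1/2$. So there are at most $2\exp(L^3T)$ sequences of cost at most $T$. Given $z$, choose a sequence maximising
\[
\sum_{u=1}^n\log\nu(z_u)-L^4\cdot(\text{cost}).
\]
Since $|\log\nu|=O(\log n)$, only sequences of cost $O(n\log n/L^4)$ can do as well as the empty one. Thus the maximum is attained, and the resulting $\nu$ lies in a family $\mathcal V$ of size $\exp(O(n\log n/L))$.

Let $w_u=\nu(z_u)^{-1/\sigma}\le W$. Appending a step $(\theta,\tau,F')$ replaces $\nu$ by a function that is at least $(1-\tau)\nu+\tau|F'|^\sigma$. By maximality, every step therefore satisfies
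\begin{equation}\label{eq:optimal}
\sum_{u=1}^n\log\bigl(1-\tau+\tau|w_uF'(z_u)|^\sigma\bigr)\le L^4\theta^{-2}.
\end{equation}
Now fix $F\in\cF$ and write $\lambda_u=|w_uF(z_u)|\le W$. We must bound $\sum_u\lambda_u^2$, and we treat small and large terms separately.

For the small terms, choose $\theta,\tau\in\Theta$ within a factor of two of $1/(WL)$ and $L^{-2\sigma-1}$ respectively. Let $F'\in\cF_\theta$ approximate $F$, and let $y_u=\min(|w_uF'(z_u)|,L)$. Using $\log(1+x)\ge x-x^2$ for $x\ge-1/2$, the $u$-th term in \eqref{eq:optimal} is at least $\tau(y_u^\sigma-1)-\tau^2L^{2\sigma}$. Together with \eqref{eq:room}, this gives
\[
\frac1n\sum_uy_u^\sigma\le1+\tau L^{2\sigma}+\frac{L^4\theta^{-2}}{\tau n}=1+O(1/L).
\]
As $\sigma>2$, the average of $y_u^2$ is also at most $1+O(1/L)$. Moreover $\min(\lambda_u,L)\le y_u+O(1/L)$, so
\begin{equation}\label{eq:small}
\frac1n\sum_{u:\lambda_u<L}\lambda_u^2\le1+O(1/L).
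\end{equation}

If $\lambda_u\ge L$ then $L/W\le|F(z_u)|\le1$. So the remaining indices can be partitioned into $O(\log^2n)$ nonempty sets of the form
\[
I=\{u:\lambda\le\lambda_u<2\lambda,\ \ 2\theta\le|F(z_u)|<4\theta\},
\]
where $L\le\lambda\le W$ and $\theta\in\Theta$. For such a set we have $\theta\ge\lambda/(4W)$. Let $F'\in\cF_\theta$ approximate $F$, so that $|w_uF'(z_u)|\ge\lambda/2$ for $u\in I$. Choose $\tau\in\Theta$ with $3\le\tau(\lambda/2)^\sigma<6$. In \eqref{eq:optimal}, the terms with $u\in I$ are at least $1$ and the others are at least $-2\tau$. Hence $|I|\le2\tau n+L^4\theta^{-2}$, and
\[
\sum_{u\in I}\lambda_u^2\le4\lambda^2|I|=O\bigl(n\lambda^{2-\sigma}+L^4W^2\bigr)=n^{1-\Omega(1)}.
\]
Adding these $O(\log^2n)$ contributions to \eqref{eq:small} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moment}]
Fix $z\in R^n$, take $\nu=\nu_z$ from Lemma~\ref{lem:weights}, and again write $w_u=\nu(z_u)^{-1/\sigma}\le W$. For $g\in\CC^n$ let $\|g\|=(\frac1n\sum_u|g_u|^2)^{1/2}$. Then there is $\kappa=1+n^{-\Omega(1)}$ such that
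\begin{equation}\label{eq:restriction}
\bigl\|(w_uF(z_u))_u\bigr\|\le\kappa\qquad\text{for all }F\in\cF.
\end{equation}
Define a complex symmetric matrix by $M_{uv}=Q^{-1/\sigma}w_uw_v\chi(z_u,z_v)$. By \eqref{eq:room}, its entries have absolute value at most $L^{1/\sigma}W\le\sqrt n/L$.

We claim that $M$ has operator norm at most $\kappa^2n$. Let $\|g\|\le1$, and define
\[
H(a)=\frac{Q^{-1/\sigma}}n\sum_vg_vw_v\chi(a,z_v),
\]
so that $(Mg)_u=nw_uH(z_u)$. By \eqref{eq:restriction} it is enough to show that $H/\kappa\in\cF$. The absolute values of the coefficients of $H$ sum to at most $Q^{-1/\sigma}W\le L$, so we only need to bound $\|H\|_\sigma$.

Let $\sigma'=\sigma/(\sigma-1)$, take any $h:R\to\CC$ with $\|h\|_{\sigma'}\le1$, and put $F=Q^{-1/\sigma}\sum_ah(a)\chi(a,\cdot)$. H\"older's inequality gives $Q^{-1/\sigma}\sum_a|h(a)|\le1$. The Hausdorff--Young inequality on $R$ says precisely that $\|F\|_\sigma\le\|h\|_{\sigma'}$. So $F\in\cF$, and by the Cauchy--Schwarz inequality and \eqref{eq:restriction},
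\[
\Bigl|\sum_ah(a)H(a)\Bigr|=\Bigl|\frac1n\sum_vg_vw_vF(z_v)\Bigr|\le\kappa.
\]
By duality $\|H\|_\sigma\le\kappa$, which proves the claim.

Every vertex of $G$ has degree $d$, and $d/\sigma=1/q$. Therefore
\[
\E\prod_{uv\in E(G)}M_{uv}=\Phi(z)\prod_{u=1}^n\bigl(p\,\nu_z(z_u)\bigr)^{-1/q}.
\]
By Lemma~\ref{lem:pairing}, the left side has absolute value at most $\exp(n^{1-\Omega(1)})$. Raising to the power $q$ and summing over $z$, we conclude that
\begin{align*}
\sum_{z\in R^n}|\Phi(z)|^q&\le p^n\exp\bigl(n^{1-\Omega(1)}\bigr)\sum_{\nu\in\mathcal V}\ \sum_{z\in R^n}\prod_{u=1}^n\nu(z_u)\\
&\le p^n\exp\bigl(n^{1-\Omega(1)}\bigr)\,|\mathcal V|\,(1+1/L)^n=p^n\exp\bigl(n^{1-\Omega(1)}\bigr).\qedhere
\end{align*}
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC91} A.~R. Barron and T.~M. Cover, Minimum complexity density estimation, \emph{IEEE Trans. Inform. Theory} 37 (1991), 1034--1054.

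\bibitem{BC78} E.~A. Bender and E.~R. Canfield, The asymptotic number of labeled graphs with given degree sequences, \emph{J. Combin. Theory Ser. A} 24 (1978), 296--307.

\bibitem{Bol80} B.~Bollob\'as, A probabilistic proof of an asymptotic formula for the number of labelled regular graphs, \emph{European J. Combin.} 1 (1980), 311--316.

\bibitem{Bou89} J.~Bourgain, Bounded orthogonal systems and the $\Lambda(p)$-set problem, \emph{Acta Math.} 162 (1989), 227--245.

\bibitem{FKS22} A.~Ferber, M.~Kwan and L.~Sauermann, Singularity of sparse random matrices: simple proofs, \emph{Combin. Probab. Comput.} 31 (2022), 21--28.

\bibitem{HHW26} Y.~He, J.~Huang and X.~Wang, Bulk universality of random regular graphs, arXiv:2610.08127.

\bibitem{HJ13} R.~A. Horn and C.~R. Johnson, \emph{Matrix Analysis}, 2nd ed., Cambridge University Press, 2013.

\bibitem{HSW26} X.~Hu, Z.~Song and X.~Wu, Sharp singularity asymptotics for discrete random matrices, arXiv:2609.39463.

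\bibitem{Hua21} J.~Huang, Invertibility of adjacency matrices for random $d$-regular graphs, \emph{Duke Math. J.} 170 (2021), 3977--4032.

\bibitem{JSS21} V.~Jain, A.~Sah and M.~Sawhney, Singularity of discrete random matrices, \emph{Geom. Funct. Anal.} 31 (2021), 1160--1218.

\bibitem{LT22} A.~E. Litvak and K.~E. Tikhomirov, Singularity of sparse Bernoulli matrices, \emph{Duke Math. J.} 171 (2022), 1135--1233.

\bibitem{Mes20} A.~M\'esz\'aros, The distribution of sandpile groups of random regular graphs, \emph{Trans. Amer. Math. Soc.} 373 (2020), 6529--6594.

\bibitem{NP23} H.~H. Nguyen and A.~Pan, A note on the singularity probability of random directed $d$-regular graphs, arXiv:2308.06461.

\bibitem{NW18} H.~H. Nguyen and M.~M. Wood, Cokernels of adjacency matrices of random $r$-regular graphs, preprint, 2018.

\bibitem{OAI26} OpenAI, GOE bulk universality for fixed-degree random regular graphs, preprint, 2026, \texttt{github.com/openai/math}.

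\bibitem{RV08} M.~Rudelson and R.~Vershynin, On sparse reconstruction from Fourier and Gaussian measurements, \emph{Comm. Pure Appl. Math.} 61 (2008), 1025--1045.

\bibitem{SWYY26} Z.~Song, H.~Wang, S.~Yin and K.~Yu, The singularity probability of dense random regular graphs, arXiv:2610.09380.

\bibitem{Vu21} V.~H. Vu, Recent progress in combinatorial random matrix theory, \emph{Probab. Surv.} 18 (2021), 179--200.

\bibitem{Wan17} W.~Wang, A simple arithmetic criterion for graphs being determined by their generalized spectra, \emph{J. Combin. Theory Ser. B} 122 (2017), 438--451.

\end{thebibliography}

\end{document}
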